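\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Integral cohomology of symplectic resolutions\\
and Sommese Vanishing modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

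\begin{document}

\maketitle

\section*{Introduction}

Consider a projective birational map $\pi:X \to Y$ from a smooth
complex symplectic variety to a normal variety, and let $E$ be one of
its fibers. In \cite{K1}, D. Kaledin proved a relative form of the
Sommese Vanishing Theorem, which in this case reads
\begin{equation}\label{van}\tag{$*$}
R^i\pi_*\Omega^j_X = 0 \qquad \text{for } i+j > \dim X.
\end{equation}
He deduced that $H^*(E,\C)$ is even and of Hodge-Tate type, and
conjectured that $H^*(E,\Z)$ is even and spanned by algebraic cycles
\cite[Conjecture 3.4]{K1}. He also suggested that an $l$-adic version
might hold in positive characteristic.

The rational form of the conjecture was obtained by Kaledin himself,
in the presence of a contracting $\Gm$-action, from his construction
of tilting bundles \cite[Corollary 1.10]{K2}. Integral results are
known for particular families, notably Springer fibers \cite{DLP} and
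quiver varieties \cite{Nak}, where they rest on an explicit
description of $X$. We know of no earlier integral result that
applies to all symplectic resolutions.

In this paper we prove three things.

Firstly, for {\em every} symplectic resolution and every fiber of
dimension $d$, the conjecture holds once $(d-2)!$ is inverted
(Theorem~\ref{int}). In particular, it holds over $\Z$ for all fibers
of dimension at most $3$, hence whenever $\dim X \leq 6$. It also
holds over $\Z$ for the central fiber of a conical resolution of any
dimension $2n$ that has a Hamiltonian torus of rank at least $n-3$
(Theorem~\ref{fixed}).

Secondly, we prove \eqref{van} in characteristic $p$ for a class of
varieties that have a Frobenius split deformation to an affine one
(Theorem~\ref{main}). There is no restriction on $p$ or on the
dimension, and no compactification or resolution of singularities is
used. This gives access to the small primes: the central fiber of a
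conical resolution with such a reduction at $p$ has no $p$-torsion in
its cohomology (Theorem~\ref{tors}).

Thirdly, a conical resolution in characteristic $p$ lifts to the Witt
vectors if the weight of its symplectic form is prime to $p$ and
$H^1(\calo)=H^2(\calo)=0$ (Theorem~\ref{lift}). The $l$-adic version
of the conjecture follows for its central fiber, in every
characteristic (Theorem~\ref{ladic}).

We do not prove the conjecture in full. For a general fiber with $d
\geq 4$, the primes $p \leq d-2$ remain open. Moreover,
Theorem~\ref{tors} concerns torsion only, and gives no algebraic
cycles.

\medskip

Theorem~\ref{int} starts from the tilting bundles of \cite{K2} and
passes from $K$-theory to cycles. For {\em smooth} projective
varieties, such a passage was made by M. Bernardara and G. Tabuada
\cite{BT} after inverting $(2d)!$, and by S. Gorchinskiy \cite{Go}
integrally for $d \leq 3$. Our fibers are singular and reducible. A
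recent fourfold of X. Lin, N. Zhang and S. Zhang \cite{LZZ} has a full
exceptional collection and $H^3 = \Z/2$, so for $d=4$ the $K$-theory of
the fiber cannot by itself give more than we obtain.

The proof of Theorem~\ref{main} is a dimension count in the manner of
P. Deligne and L. Illusie \cite{DI}, based on A. Petrov's
decomposition of the de Rham complex \cite{P}. The role of the ample
line bundle is taken over by a deformation parameter, modelled on the
twistor deformation of \cite{K2}. Integral $p$-adic Hodge theory was
applied to conical resolutions earlier by D. Kubrak and A. Prikhodko
\cite{KP}. Theorem~\ref{lift} is an arithmetic form of the rigidity of
conical symplectic varieties, due to Y. Namikawa \cite{Nam}.

\section{Statements and preliminaries.}

By a {\em symplectic resolution} over an algebraically closed field
$k$ we mean a projective birational map $\pi:X \to Y$, with $Y$ normal
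and irreducible, and $X$ smooth and equipped with a closed
non-degenerate $2$-form $\omega$. Fibers are taken with their reduced
structure. We put $\Lambda_d = \Z[1/(d-2)!]$ for $d \geq 2$, and
$\Lambda_0 = \Lambda_1 = \Z$. Thus a prime $p$ is not invertible in
$\Lambda_d$ exactly when $p \geq d-1$.

\begin{theorem}\label{int}
Let $\pi:X \to Y$ be a symplectic resolution over $\C$, let $y \in Y$
be a closed point, and let $E = \pi^{-1}(y)$ have dimension $d$.
\begin{enumerate}
\item The groups $H_m(E,\Lambda_d)$ and $H^m(E,\Lambda_d)$ vanish for
odd $m$, and are free over $\Lambda_d$ for even $m$.
\item The homology $H_*(E,\Lambda_d)$ is spanned by classes of
subvarieties of $E$.
\item For some \'etale neighborhood $U$ of $y$, the cohomology
$H^*(E,\Lambda_d)$ is spanned by restrictions of classes of
subvarieties of $X \times_Y U$.
\end{enumerate}
\end{theorem}

Note that $2d \leq \dim X$, because $\pi$ is semismall \cite[Lemma
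3.1]{K1}.

For the second theorem, let $k$ have characteristic $p > 0$, and let
$\X$ be smooth of relative dimension $N$ over $\A^1 = \Spec k[t]$.
Write $\X'$ for its base change under the absolute Frobenius of
$\A^1$, and $F:\X \to \X'$ for the relative Frobenius.

\begin{theorem}\label{main}
Let $\pi:\X \to \Y$ be a proper map to a scheme of finite type over
$\A^1$. Assume that $\pi$ is finite over $\{t \neq 0\}$. Assume also
that the following holds over a neighborhood of every point $\eta \in
\Y$, closed or not, at which $t$ vanishes.
\begin{itemize}
\item[{\rm (a)}] The map of $\calo_{\X'}$-modules $\calo_{\X'} \to
F_*\calo_\X$ splits.
\item[{\rm (b)}] There are functions $q_1,\dots,q_r$ on $\Y$ that give
a transcendence basis of $k(\eta)$ over $k$, and vector fields
$\xi_1,\dots,\xi_r$ on $\X/\A^1$ with $\xi_a(q_b) = \delta_{ab}$.
\end{itemize}
Then $R^i\pi_*\Omega^j_{\X/\A^1} = 0$ for $i+j > N$, and the fiber $X
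= \{t=0\} \subset \X$ satisfies \eqref{van}.
\end{theorem}

Condition (b) is a substitute for generic smoothness. In symplectic
examples the $\xi_a$ are combinations of Hamiltonian vector fields;
see Corollary~\ref{spr}.

A projective map $X \to Y$ from a smooth variety to an affine one will
be called {\em conical} if it is equivariant for actions of $\Gm$, and
$\calo(Y)$ is non-negatively graded with only constants in degree $0$.
The {\em central fiber} is the fiber over the fixed point of $Y$. For
a conical symplectic resolution, we require in addition that $\omega$
be homogeneous of some weight $w > 0$.

\begin{theorem}\label{lift}
Let $X \to Y$ be a conical symplectic resolution over an algebraically
closed field $k$ of characteristic $p > 0$. Assume that $p \nmid w$
and $H^1(X,\calo_X) = H^2(X,\calo_X) = 0$. Then the map, the action
and the form lift to a projective map ${\bf X} \to {\bf Y}$ over the
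Witt vectors $W = W(k)$, with ${\bf X}$ smooth over $W$. Its geometric
generic fiber is a conical symplectic resolution.
\end{theorem}

We need four lemmas. The first is a standard consequence of the
Bia\l ynicki-Birula decomposition (compare \cite{Br}).

\begin{lemma}\label{bb}
Let $X \to Y$ be conical, with central fiber $E$, and let $F_a$ be the
components of $X^{\Gm}$. They are smooth and projective. There are
integers $c_a \geq 0$ with the following properties.
\begin{enumerate}
\item In Betti or $l$-adic theory, algebraic correspondences induce
isomorphisms
$$
\bigoplus_a H^{m-2c_a}(F_a) \cong H^m(X) \cong H^m(E), \qquad
\bigoplus_a H_{m-2c_a}(F_a) \cong H_m(E).
$$
Over $\C$, the Grothendieck group $G_0(E)$ of coherent sheaves and the
topological $K$-homology of $E$ have compatible decompositions of the
same kind.
\item The space $H^i(F_a,\Omega^j)$ is a direct summand of
$H^{i+c_a}(X,\Omega^{j+c_a})$.
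\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_a$ and $R_a$ be the sets of points $x$ such that $sx$ has a
limit in $F_a$ as $s \to 0$ and as $s \to \infty$, respectively. The
$A_a$ partition $X$, and the $R_a$ partition $E$. Both are bundles of
affine spaces over $F_a$, and they meet transversally along $F_a$. Put
$c_a = \operatorname{codim} A_a$.

Let $h(a)$ be the weight on $F_a$ of an equivariant ample line bundle,
with the sign chosen so that $h$ increases from the limit at $0$ to
the limit at $\infty$. The boundary of $A_a$ lies in the union of the
$A_b$ with $h(b) > h(a)$. The boundary of $R_a$ lies in the union of
the $R_b$ with $h(b) < h(a)$. So both partitions come from filtrations
by closed subsets. The closures $\alpha_a \subset F_a \times X$ and
$\beta_a \subset E \times F_a$ of the graphs of the two projections
split the corresponding localization sequences. This proves (1), since
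$H^m(X) \cong H^m(E)$ by proper base change and the contraction of $Y$.

The same inequalities give $\overline{A}_a \cap \overline{R}_a = F_a$.
By transversality, $\beta_a \circ \alpha_a$ is the diagonal of $F_a$.
Correspondences that are proper over the target act on Hodge
cohomology in any characteristic, compatibly with composition
\cite{CR}. This proves (2).
\end{proof}

The next lemma is Petrov's argument, taken relative to $\A^1$.

\begin{lemma}\label{split}
Assume that $\calo_{\X'} \to F_*\calo_\X$ splits, and let $\Phi$ be
the absolute Frobenius of $\X$. Then in the derived category of
$\calo_\X$-modules we have
$$
\Phi_*\Omega^\bullet_{\X/\A^1} \cong
\bigoplus_j \left(\Omega^j_{\X/\A^1}[-j]\right)^{\oplus p}.
$$
\end{lemma}

\begin{proof}
Put $C = F_*\Omega^\bullet_{\X/\A^1}$. By a theorem of B. Bhatt and V.
Vologodsky, valid for every smooth morphism in characteristic $p$, the
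complex $F^*C$ is isomorphic to the sum of its shifted cohomology
sheaves \cite[Section 3]{P}. This property passes to $F_*F^*C = C
\otimes F_*\calo_\X$, and then to its direct summand $C$. The Cartier
isomorphism now gives $C \cong \bigoplus_j\Omega^j_{\X'/\A^1}[-j]$.
Push this forward along $\X' \to \X$, and note that $k[t]$ is free of
rank $p$ over its subring of $p$-th powers.
\end{proof}

\begin{lemma}\label{conn}
Let $K = k(q_1,\dots,q_r)$, with $k$ perfect of characteristic $p$.
Let $M$ be a finite-dimensional $K$-vector space with additive
operators $L_1,\dots,L_r$ such that $L_a(fx) = fL_ax + (\partial
f/\partial q_a)x$. Then
$$
\dim_{K^p}\Bigl(M\big/\sum_a L_aM\Bigr) \leq \dim_K M.
$$
\end{lemma}

\begin{proof}
The space $M^* = \Hom_{K^p}(M,K^p)$ is a $K$-vector space of the same
dimension as $M$. The operators $D_a\lambda = -\lambda \circ L_a$
satisfy the same Leibniz rule, and their common kernel is dual to
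$M/\sum L_aM$. So it suffices to show that vectors of this kernel that
are independent over $K^p$ are independent over $K$. If not, take a
shortest relation $\sum f_i\lambda_i = 0$ with $f_1 = 1$. Applying
$D_a$ gives a shorter one, so all the partial derivatives of all the
$f_i$ vanish. Then $f_i \in K^p$, a contradiction.
\end{proof}

Finally, for a complex projective variety $Z$, possibly reducible,
write $K^*(Z)$ and $K_*^{top}(Z)$ for its topological $K$-theory and
$K$-homology. We will use the natural map $G_0(Z) \to K_0^{top}(Z)$ of
\cite{BFM}. It commutes with proper direct images and with tensor
products by vector bundles.

\begin{defn}
A connected variety $Z$ as above is {\em $K$-cellular} if $K_1^{top}(Z) = 0$, and the
map $G_0(Z) \to K_0^{top}(Z)$ is an isomorphism of free abelian groups.
\end{defn}

By universal coefficients, we then have $K^1(Z) = 0$ and $K^0(Z) =
\Hom(G_0(Z),\Z)$.

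\begin{lemma}\label{cell}
In the setting of Theorem~\ref{int}, the fiber $E$ is $K$-cellular.
Moreover, if $X^h$ is the base change of $X$ to the henselization of
$Y$ at $y$, then restriction of vector bundles gives an isomorphism
$K_0(X^h) \cong K^0(E)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4 and Lemma 1.2]{K2}, over an \'etale neighborhood
of $y$ there is a vector bundle ${\mathcal E}$ such that ${\rm
RHom}({\mathcal E},-)$ identifies the bounded derived category of
coherent sheaves with that of finitely generated modules over $R =
\operatorname{End}({\mathcal E})$. We pass to the henselization. Then
$R$ is finite over a henselian local ring. Hence it has finitely many
simple modules $S_1,\dots,S_\nu$, and their projective covers give a
basis of $K_0(X^h)$.

Complexes supported on $E$ correspond to complexes with cohomology of
finite length. By d\'evissage, the $S_i$ therefore induce an
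equivalence $K(\C)^\nu \cong G(E)$ of algebraic $K$-theory spectra. In
particular $G_0(E) = \Z^\nu$, and the Euler pairing between $K_0(X^h)$
and $G_0(E)$ is perfect.

By Thomason's theorem \cite{T}, the $G$-theory of a complex projective
variety, taken modulo a large prime power and with the Bott element
inverted, is its topological $K$-homology with the same coefficients.
Thus the map $K_*^{top}({\rm pt})^\nu \to K^{top}_*(E)$ given by the
$S_i$ is bijective with coefficients modulo a power of any prime. All
the groups are finitely generated, so it is bijective. Hence $E$,
which is connected since $Y$ is normal, is $K$-cellular. The last claim
follows because $K_0(X^h)$ and $K^0(E)$ are both dual to $G_0(E)$.
\end{proof}

\section{Proofs.}

We begin with the topological part of Theorem~\ref{int}.

\begin{prop}\label{ahss}
Let $Z$ be $K$-cellular of dimension $d$, and let $p \geq d-1$ be a
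prime. Then $H_*(Z,\Z_{(p)})$ is even, free, and spanned by classes of
subvarieties.
\end{prop}

\begin{proof}
The Chern character shows that $H^{odd}(Z,\Q) = 0$. If a topological
line bundle $L$ has torsion first Chern class, then $[L]-1$ is torsion
in $K^0(Z)$. So $[L] = 1$, and $c_1(L) = 0$. Thus $H^2(Z,\Z)$ is
torsion-free, and $H_1(Z,\Z) = 0$.

From now on, localize all groups at $p$. The differentials $d_r$ in
the Atiyah-Hirzebruch spectral sequences have torsion images, and they
vanish unless $r \geq 2p-1$. In our case this means $r \geq 2d-3$.

\medskip
\noindent{\em Step 1: parity.} Consider the spectral sequence for
$K^*(Z)$. No non-zero differential starts in degree $0$ or $1$. None
starts in degree $2$, since $H^2$ is spanned by Chern classes of line
bundles. A differential that starts in degree at least $3$ ends in
degree at least $2d$, where the cohomology is torsion-free. So the
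sequence degenerates. As $K^1(Z) = 0$, we get $H^{odd}(Z) = 0$, and
therefore $H_{even}(Z)$ is torsion-free.

Now consider the spectral sequence for $K^{top}_*(Z)$. Its
differentials end in degree at most $3$. The groups $H_0$, $H_1$, $H_2$
are torsion-free, so they receive none. A differential into $H_3$ must
start in $H_{2d}$. This group is spanned by the classes of the
$d$-dimensional components $V \subset Z$, and they survive because
they are represented by $[\calo_V]$. So this sequence also
degenerates, and $H_{odd}(Z) = 0$.

\medskip
\noindent{\em Step 2: $CH_{d-1}(Z)$ has no $p$-torsion.} Let $\gamma$
be an integral cycle with $p\gamma = \operatorname{div} f$, where $f$
is a collection of rational functions on the $d$-dimensional
components. Choose a closed subset $B$ of dimension less than $d$ such
that $U = Z \setminus B$ is smooth of pure dimension $d$ and $f$ is
invertible on $U$. The Kummer class of $f$ lies in the middle term of
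the exact sequence
$$
H_{2d-1}(Z,\Z/p) \longrightarrow H^1(U,\Z/p) \longrightarrow
H_{2d-2}(B,\Z/p).
$$
Its image on the right is $\operatorname{div} f \bmod p$, which is
zero. The left term vanishes by Step 1. Hence $f = g^p$, and $\gamma =
\operatorname{div} g$.

\medskip
\noindent{\em Step 3: cycles.} The group $G_0(Z) = K_0^{top}(Z)$ has
the filtration $D_i$ by dimension of support. It also has the skeletal
filtration $T_i \supset D_i$, and $T_i/T_{i-1} = H_{2i}(Z)$ by Step 1.
The cycle map factors as
\begin{equation}\label{fac}
CH_i(Z) \twoheadrightarrow D_i/D_{i-1} \longrightarrow T_i/T_{i-1}.
\end{equation}
So it suffices to prove that $Q_i = T_i/D_i$ vanishes for every $i$.

By the Riemann-Roch theorem for singular varieties, the isomorphism
$G_0(Z) \cong K_0^{top}(Z)$ becomes the cycle map after tensoring with
$\Q$. Hence \eqref{fac} is rationally bijective, and the $Q_i$ are
finite. We have $Q_0 = Q_d = 0$. If $Q_i = 0$ and $CH_i(Z)$ is
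torsion-free, then \eqref{fac} is bijective, and so $Q_{i-1} = 0$. This
applies to $i=d$ and, by Step 2, to $i = d-1$. Thus $Q_{d-1} = Q_{d-2} =
0$.

It remains to treat $0 < i < d-2$. Embed $Z$ in a smooth variety of
dimension $n$, and identify $G_0(Z)$ with the Grothendieck group of
perfect complexes supported on $Z$. Let $\psi$ be the Adams operation
attached to a primitive root $a$ modulo $p$. It preserves each $D_j$
and acts on $D_j/D_{j-1}$ by $a^{n-j}$ \cite[\S\S 4--5]{GS}. As $T_j$
is the saturation of $D_j$, the same is true for $T_j$. Now $Q_i$ is a
quotient of $T_i/T_0$ and a subgroup of $D_{d-2}/D_i$. It is therefore
killed by both
$$
\prod_{1 \leq j \leq i}(\psi - a^{n-j}) \qquad\text{and}\qquad
\prod_{i < j' \leq d-2}(\psi - a^{n-j'}).
$$
Here $0 < j'-j \leq d-3 < p-1$, so the two polynomials are coprime
modulo $p$. Hence $Q_i = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{int}]
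All the groups are finitely generated, so we may localize at a prime
$p \geq d-1$. Then (1) and (2) follow from Lemma~\ref{cell} and
Proposition~\ref{ahss}.

For (3), consider the group $K_0(X^h) = K^0(E)$. Let $D^i$ be its
filtration by codimension of support in $X^h$. Let $T^i \supset D^i$
be the skeletal filtration, for which $T^i/T^{i+1} = H^{2i}(E)$ by
Step 1 above. The cycle map followed by restriction to $E$ factors as
$$
CH^i(X^h) \twoheadrightarrow D^i/D^{i+1} \longrightarrow T^i/T^{i+1},
$$
and the kernel of the first arrow is torsion. The Adams operation
$\psi$ acts by $a^i$ on the $i$-th graded piece of either filtration.
So the filtrations agree rationally, and the groups $Q^i = T^i/D^i$
are finite. We have to show that they vanish.

For a smooth complex variety $V$, the $p$-torsion subgroup
$CH^1(V)[p]$ is a quotient of $H^1(V,\Z/p)$ by Kummer theory. The
group $CH^2(V)[p]$ is functorially a subquotient of $H^3(V,\Z/p)$, by
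the theorem of Bloch and Merkurjev-Suslin \cite[\S 18]{MS}. Take the
limit over the varieties $V = X \times_Y U$. By proper base change and
(1), the two cohomology groups vanish in the limit. Thus $CH^i(X^h)$,
and with it $D^i/D^{i+1}$, is torsion-free for $i \leq 2$. If $Q^i =
0$, then $Q^{i+1}$ is a finite subgroup of $D^i/D^{i+1}$. Starting from
$Q^0 = 0$, we get $Q^i = 0$ for $i \leq 3$.

For $3 < i \leq d$, the group $Q^i$ is a quotient of $T^i$ and a
subgroup of $D^3/D^i$. It is therefore killed by $\prod_{i \leq j' \leq
d}(\psi - a^{j'})$ and by $\prod_{3 \leq j < i}(\psi - a^j)$. Again $0
< j'-j \leq d-3 < p-1$, so $Q^i = 0$. Finally, any finite set of cycles
on $X^h$ is defined over one \'etale neighborhood of $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put
$$
{\mathcal M}^m = \bigoplus_{i+j=m}R^i\pi_*\Omega^j_{\X/\A^1}.
$$
For $m > N$, only terms with $i > 0$ occur, so ${\mathcal M}^m$ is
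supported on $\{t=0\}$. Suppose that these sheaves are not all zero.
Let $\eta$ be a generic point of the union of their supports, and put
$M^m = {\mathcal M}^m_\eta$ for every $m$. Fix the largest $m$ with
$M^m \neq 0$. Then $m > N$, and $M^m$ has finite length over
$\calo_{\Y,\eta}$.

Choose $q_a$ and $\xi_a$ as in (b). The field $K = k(q_1,\dots,q_r)$
lies in $\calo_{\Y,\eta}$, and the residue field is finite over it. So
$\mu = \dim_K M^m$ is finite and positive. We compute in two ways the
dimension over $K^p$ of
$$
H = \bigl(R^m\pi_*\Omega^\bullet_{\X/\A^1}\bigr)_\eta.
$$

On the one hand, (a) and Lemma~\ref{split} give an isomorphism
$(M^m)^{\oplus p} \cong H$ that takes multiplication by $f \in K$ to
multiplication by $f^p$. Thus $\dim_{K^p}H = p\mu$.

On the other hand, the Hodge-de Rham spectral sequence is $K^p$-linear,
and its first page is $M^\bullet$ with the differential induced by $d$.
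Hence
$$
\dim_{K^p}H \leq \dim_{K^p}\bigl(M^m/dM^{m-1}\bigr).
$$
The Lie derivative along $\xi_a$ acts on $M^\bullet$ as $L_a =
d\iota_a + \iota_ad$, where $\iota_a$ is contraction with $\xi_a$.
Since $M^{m+1} = 0$, we have $L_aM^m \subset dM^{m-1}$. Since $\xi_a$
restricts to $\partial/\partial q_a$ on $K$, Lemma~\ref{conn} applies to
$M^m$. It gives $\dim_{K^p}H \leq \mu$.

So $p\mu \leq \mu$, which is absurd. This proves the first claim. The
second follows from the long exact sequence attached to multiplication
by $t$ on $\Omega^j_{\X/\A^1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
We first construct compatible lifts $(X_m,\omega_m)$ over $W/p^m$, with
$\Gm$-actions, such that $\omega_m$ is closed and of weight $w$. On any
such lift, let $\epsilon$ be the vector field that generates the
action. On forms of weight $w$ we have
\begin{equation}\label{euler}
d\iota_\epsilon + \iota_\epsilon d = w.
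\end{equation}
Since $w$ is invertible, the weight $w$ part of the de Rham complex is
exact over every invariant open set.

Suppose that $(X_m,\omega_m)$ is given. By Sumihiro's theorem, $X$ is
covered by invariant affine open sets $U$. As $\Gm$ is linearly
reductive, each $U_m$ has a smooth equivariant lift over $W/p^{m+1}$,
unique up to isomorphism. By \eqref{euler}, we have $\omega_m = d\alpha$
with $\alpha$ of weight $w$. Lifting $\alpha$, we lift $\omega_m$.

Two lifts of $\omega_m$ differ by $p^m\beta$, where $\beta$ is a closed
$2$-form of weight $w$ on $U$. By \eqref{euler} and non-degeneracy,
$\beta = d\iota_\xi\omega$ for an invariant vector field $\xi$. So the
two lifts are related by the automorphism $1+p^m\xi$. Such an
automorphism preserves the form exactly when $\iota_\xi\omega$ is
closed, that is, when it equals $df$ for a unique function $f$ of
weight $w$. Thus the obstruction to gluing the local lifts is a \v{C}ech
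class in the weight $w$ part of $H^2(X,\calo_X)$, and it vanishes.

Choose an equivariant ample line bundle $L$ on $X$ with $H^1(X,L^a) =
0$ for all $a \geq 0$. It lifts equivariantly to all the $X_m$, since
the obstructions lie in the weight $0$ part of $H^2(X,\calo_X)$. Let
$$
S = \bigoplus_{a \geq 0}S_a, \qquad
S_a = \bigoplus_{b \in \Z}\varprojlim_m H^0(X_m,L^a)_b,
$$
where the index $b$ denotes the weight. Each limit is a free $W$-module
of finite rank, and $S_a/p^m = H^0(X_m,L^a)$. The algebra $S/p$ is
finitely generated, so $S$ is finitely generated by Nakayama's lemma
in each bidegree. Put ${\bf X} = \operatorname{Proj}S$ and ${\bf Y} =
\Spec S_0$. Then ${\bf X}$ is flat over $W$ and projective over ${\bf
Y}$, and it reduces to $X_m$ modulo $p^m$.

Every non-empty closed invariant subset of ${\bf X}$ meets $X$.
Indeed, its image in ${\bf Y}$ is closed and invariant, so it contains
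the closed point of the vertex $\Spec W \subset {\bf Y}$. In
particular, ${\bf X}$ is smooth over $W$. The weight spaces of all the
groups $H^i({\bf X},\Omega^j_{{\bf X}/W})$ are finite over $W$. Hence the
$\omega_m$ come from a closed form on ${\bf X}$, and $H^0({\bf
X},\calo) = S_0$. The degeneracy locus of this form is closed and
invariant and misses $X$, so it is empty.

The geometric generic fiber of ${\bf X}$ is connected, as its invariant
functions are constant. The locus where ${\bf X} \to {\bf Y}$ is
quasi-finite is open and non-empty, so by flatness it meets the generic
fiber. Since ${\bf Y}$ is the affinization of ${\bf X}$, the map on
geometric generic fibers is birational onto a normal variety.
\end{proof}

\section{Applications.}

For a conical resolution, the dimension of the fiber in
Theorem~\ref{int} can be replaced by a number that is often much
smaller.

\begin{theorem}\label{fixed}
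Let $X \to Y$ be a conical symplectic resolution over $\C$, with
central fiber $E$, and let $e = \dim X^{\Gm}$. Then $H_*(E,\Lambda_e)$
and $H^*(E,\Lambda_e)$ are even and free. They are spanned by cycles
on $E$ and on $X$, respectively. The same holds over $\Z$ if $\dim X =
2n$ and a torus of rank at least $n-3$ acts faithfully on $X$,
preserving $\omega$ and commuting with $\Gm$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{cell} and \ref{bb}, each fixed component $F_a$ is
$K$-cellular. Apply Proposition~\ref{ahss} and Poincar\'e duality to
$F_a$, and return to $E$ by Lemma~\ref{bb}.

Let $T$ be a torus of rank $r$ as in the statement. Its weights on the
normal spaces to $X^T$ span the character lattice and come in opposite
pairs. So $X^T$ is symplectic of dimension at most $2(n-r)$. The
$\Gm$-fixed locus in $X^T$ is isotropic, hence of dimension at most
$n-r \leq 3$. It is the fixed locus of a new conical action, namely a
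high power of the given one multiplied by a generic cocharacter of $T$.
\end{proof}

Next comes the $l$-adic statement.

\begin{theorem}\label{ladic}
Let $X \to Y$ be as in Theorem~\ref{lift}, with central fiber $E$, and
let $l \neq p$ be a prime. Then $H_*(E,\Q_l)$ and $H^*(E,\Q_l)$ are
even, and are spanned by cycles on $E$ and on $X$, respectively. If $l
\geq \dim X^{\Gm} - 1$, the same holds with coefficients in $\Z_l$, and
the groups are free.
\end{theorem}

\begin{proof}
The fixed locus of the lift ${\bf X}$ is smooth over $W$. It lies over
the vertex of ${\bf Y}$, so it is projective over $W$. The geometric
generic fiber of ${\bf X}$ is defined over a countable algebraically
closed field, which we embed in $\C$. As in the proof of
Theorem~\ref{fixed}, the cohomology of its fixed components is even,
free and algebraic, with the stated coefficients. These properties
pass to the components of $X^{\Gm}$, by smooth proper base change and
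specialization of cycles. Now apply Lemma~\ref{bb}.
\end{proof}

\begin{remark}
When $p$ divides $w$, new phenomena occur. Glue two copies of $\A^4$,
with coordinates $(u,v,t,s)$ and $(u',v',t,s)$, by
$$
u' = u^{-1}, \qquad v' = -u^2v - t^pu.
$$
Since $d(t^p) = 0$, the form $du \wedge dv + dt \wedge ds$ is globally
defined. Give $u,v,t,s$ the weights $0,p,1,p-1$. The functions $x=v$,
$y=-v'$, $z=uv$ exhibit the result as a conical symplectic resolution,
of weight $p$, of $\{xy = z(z+t^p)\} \times \A^1$. The singular locus
of this variety is a line. In characteristic $0$, the singular locus
is a finite union of symplectic leaves and has even dimension.
\end{remark}

We now return to the primes that Theorem~\ref{int} leaves out. Let $V$
be a complete discrete valuation ring with algebraically closed residue
field of characteristic $p$, and fix an embedding $V \subset \C$. Let
${\bf Y}$ be the spectrum of a finitely generated non-negatively graded
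$V$-algebra whose part of degree $0$ is $V$. Let ${\bf X} \to {\bf Y}$
be a projective $\Gm$-equivariant map, with ${\bf X}$ smooth over $V$.

\begin{theorem}\label{tors}
Assume that the special fiber $X$ of ${\bf X}$ is symplectic and
satisfies \eqref{van}; for instance, let it lie in a family as in
Theorem~\ref{main}. Let $E$ be the central fiber of ${\bf X}_\C$. Then
$H^*(E,\Z_{(p)})$ is even and free.
\end{theorem}

\begin{proof}
As in \cite{K1}, we use the isomorphism $\Omega^j_X \cong \Omega^{\dim
X - j}_X$. It exists in every characteristic, since $\Omega^1_X$ is
self-dual and the Pfaffian trivializes its determinant. So \eqref{van}
gives $H^i(X,\Omega^j) = 0$ for $i > j$.

By Lemma~\ref{bb}, the same vanishing holds on every component $F_a$
of $X^{\Gm}$. By Serre duality, $H^i(F_a,\Omega^j) = 0$ for all $i
\neq j$. Hence $F_a$ has no de Rham cohomology in odd degrees.

Now $F_a$ is the special fiber of a component ${\bf F}_a$ of ${\bf
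X}^{\Gm}$, which is smooth and projective over $V$. The inequality of
Bhatt-Morrow-Scholze \cite[\S 1.1]{BMS} says that
$$
\dim H^m({\bf F}_{a,\C},\Z/p) \leq \dim H^m_{DR}(F_a).
$$
Lemma~\ref{bb} over $\C$ therefore gives $H^{odd}(E,\Z/p) = 0$, and the
claim follows by universal coefficients.
\end{proof}

The hypotheses can hold at primes far smaller than the dimension, as
the Springer resolution shows. The second claim below is contained in
\cite{DLP}, where it is proved by an analysis of the fibers type by
type.

\begin{corr}\label{spr}
Let $G$ be a simply connected semisimple group, and let $p$ be a very
good prime for $G$. In characteristic $p$ we have
$H^i(T^*(G/B),\Omega^j) = 0$ for $i > j$. Over $\C$, the cohomology of
every Springer fiber of $G$ has no $p$-torsion.
\end{corr}

\begin{proof}
Let $\lambda$ be a regular element of the Cartan subalgebra. Put
$$
\X = G \times^B ({\mathfrak n} + k\lambda), \qquad \Y = \g \times \A^1,
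$$
with $t$ the coefficient of $\lambda$. The fiber over $t=0$ is $X =
T^*(G/B)$, and $\X \to \Y$ is finite over $\{t \neq 0\}$.

By \cite{KLT}, the variety $X$ is Frobenius split, and $H^1(X,\calo) =
0$. Then $t$ acts surjectively on the non-negatively graded module
$H^1(\X,\calo)$, so this module vanishes. The relative canonical bundle
of $\X$ is trivial, so the sheaf $F_*\calo_\X$ is self-dual. Hence a
splitting of $X$ extends to a map $\sigma:F_*\calo_\X \to \calo_{\X'}$.
By properness, $\sigma(1)$ is invertible over a neighborhood of
$\{t=0\}$ in $\Y$. This gives (a).

Condition (b) is trivial outside the image of $\X$. There are finitely
many nilpotent orbits, so any other point $\eta$ with $t=0$ lies on one
of them. Choose the $q_b$ to be a separating transcendence basis at
$\eta$. Their differentials along the orbit are then independent at
$\eta$. In very good characteristic the orbit maps are separable, so
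the vector fields coming from $\g$ span the tangent spaces of the
orbit. Thus $r$ of these fields have an invertible matrix
$(\xi_a(q_b))$ near $\eta$, and suitable combinations of them satisfy
(b). Theorem~\ref{main} now gives \eqref{van} for $X$, and with it the
first claim.

By \cite{Pr}, every nilpotent orbit over $\C$ has a representative $x$
over $W(\overline{\mathbb F}_p)$ with the following property. There is
a cocharacter $\rho$, with weight spaces $\g(i)$, such that $x \in
\g(2)$ and $[x,\g]$ contains every $\g(i)$ with $i > 0$ modulo $p$. Lift a
graded complement of $[x,\g]$ modulo $p$ to a graded submodule
${\mathfrak v}$, and put ${\bf Y} = x + {\mathfrak v}$. The action
$s^2\rho(s)^{-1}$ contracts ${\bf Y}$ to $x$, and the map $a:G \times
{\bf Y} \to \g$ is smooth. So the preimage ${\bf X}$ of ${\bf Y}$ in
$T^*(G/B)$ is smooth. The linear equations of ${\bf Y}$ have a
non-degenerate matrix of Poisson brackets at $x$ modulo $p$. Hence ${\bf
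X}$ is symplectic along the fiber over this point, and therefore
everywhere.

Finally, work modulo $p$. The variety $G \times {\bf X}$ is the base
change of $X$ along $a$. Its sheaf $\Omega^j$ is filtered by tensor
products of the pullbacks of $\Omega^{j-b}_X$ and of the relative forms
$\Omega^b_a$. By flat base change and the projection formula, $G \times
{\bf X}$ satisfies \eqref{van}. By the K\"unneth formula, so does ${\bf
X}$. Theorem~\ref{tors} now applies.
\end{proof}

Theorem~\ref{tors} needs only the vanishing \eqref{van}, and not a
Frobenius splitting. A positive answer to the following question would
therefore prove the parity half of Kaledin's conjecture for the central
fibers of all conical resolutions.

\begin{question}
Does every conical symplectic resolution over $\C$ have, at every
prime, a smooth conical model whose special fiber is symplectic and
satisfies \eqref{van}?
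\end{question}

\end{document}
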